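\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\Ot}{\widetilde O}
\newcommand{\one}{\mathbf 1}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{An almost linear time inner-outer iteration for nonlinear equations and complementarity problems with a large nonsymmetric $M$-matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the system $Ax+\varphi(x)=0$ with bound constraints, where $A$ is a sparse nonsingular $M$-matrix and each $\varphi_i$ is an arbitrary nondecreasing function of $x_i$. We present a multilevel inner-outer iteration and prove that it solves the system in $m^{1+o(1)}$ operations, where $m$ is the number of nonzero entries of $A$. The condition number and the accuracy enter only through their logarithms. The matrix need not be symmetric, and $\varphi$ need not be convex or continuous. Up to a subpolynomial factor, the nonlinear problem therefore costs no more than one matrix-vector product. The analysis is first done for Laplacians of Eulerian graphs and is then extended to $M$-matrices and to $H$-matrices with positive diagonal. It gives almost linear time algorithms for the linear complementarity problem with such a matrix, for optimal stopping and two-player stopping games on a discounted Markov chain, and for the positive eigenvector of a nonlinear perturbation of an $M$-matrix. To our knowledge, such bounds were previously known only in the symmetric case.
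\end{abstract}

\section{Introduction}

Convection-diffusion equations, Markov chains and economic networks lead to large sparse $M$-matrices that are usually not symmetric. In many models the matrix $A$ is accompanied by a local nonlinearity, or by bounds on the unknowns such as positivity. One then has to solve
\begin{equation}\label{intro}
Ax+\varphi(x)=0,\qquad a\le x\le b,
\end{equation}
where $\varphi_i$ is a nondecreasing function of $x_i$, and the $i$th equation becomes an inequality when $x_i$ reaches a bound. This class contains discretized semilinear and obstacle problems \cite{OR}, the linear complementarity problem (LCP) \cite{CPS}, optimal stopping, and the clearing of financial networks \cite{EN}. A close relative is the nonlinear eigenproblem $Ax+g(x)\circ x=\lambda x$, $x>0$ \cite{CKMS,Liu}.

Linear problems with an $M$-matrix are well understood. The Noda iteration \cite{Noda} finds the smallest eigenpair by inverse iteration with positive iterates. Jia, Lin and Liu \cite{JLL} studied it under the hypothesis that the inner systems can only be solved iteratively, and gave residual tolerances that keep the iterates positive. The total cost of an inner-outer method was settled later. With the directed Laplacian solvers of Cohen et al.\ \cite{CKP17,CKK18}, the method of Ahmadinejad, Jambulapati, Saberi and Sidford \cite{AJSS} solves linear systems and Perron eigenproblems in $\Ot(m)$ operations. Here $A$ has order $n$ and $m$ nonzero entries, and $\Ot$ hides powers of the logarithms of the size, the condition number and the accuracy.

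For (\ref{intro}) there has been a polynomial gap. Chandrasekaran's method \cite{Cha} for the LCP may solve $n$ linear systems. The known bounds for relaxation and splitting methods \cite{OR,Bai} grow polynomially with the condition number, and multigrid methods \cite{BC} are designed for discretized differential operators. The best bound that we can derive from existing results for a general nonsymmetric $M$-matrix LCP is $\Ot(m\sqrt n)$. It comes from scaling the problem so that it is monotone, and using the linear solvers above in an interior point method \cite{KMY}.

The symmetric case is different, because (\ref{intro}) then minimizes a convex energy. Chen, Peng and Wang \cite{CPW} solved the Laplacian obstacle problem in nearly linear time. The convex flow algorithm of \cite{CKL} treats general convex costs in almost linear time, and Liu, Sidford and Tu \cite{LST} recently gave a fast parallel algorithm for symmetric $M$-matrix scaling. For a nonsymmetric $A$ there is no such energy. The directed linear solvers do not help directly either, since they square the matrix or eliminate arbitrary unknowns, and both operations destroy the componentwise form of $\varphi$.

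In this paper we close the gap. Let $N$ bound the size, the condition number and the reciprocal of the accuracy. We prove in Theorem~\ref{main} that (\ref{intro}) can be solved in
\begin{equation}\label{cost}
\mathcal T(m,N)=m\,\exp\!\Big(O\big(\sqrt{\log m\,\log\log N}\big)\Big)\,\log^{O(1)}N
\end{equation}
operations, for every nonsingular $M$-matrix and, more generally, every $H$-matrix with positive diagonal. The bound is $m^{1+o(1)}$ whenever $\log N=m^{o(1)}$. The functions $\varphi_i$ are only evaluated, $O(\log N)$ times each. Their size, slopes and smoothness do not affect the cost.

The method contracts a spanning forest of the graph of $A$, reducing the size by a factor $\beta$. Unknowns can be eliminated along a forest without changing the form of (\ref{intro}). The main new step is an estimate for the skew-symmetric part of the matrix. We write it as a sum of signed areas of closed walks, and deduce that contraction disturbs it no more than the symmetric part. As a result, $\Ot(\beta)$ coarse solves suffice. This just balances the reduction in size, so the recursion has almost linear cost.

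Several ingredients come from earlier work. Preconditioning by a forest attached to a small core is due to M\k{a}dry \cite{Mad}, building on Spielman and Teng \cite{ST}. Its combination with the elimination of piecewise defined functions is due to Chen, Peng and Wang \cite{CPW}, which is the work closest to ours. Enlarging the symmetric part of a directed Laplacian to make it easier to approximate is an idea of Kyng, Meierhans and Probst Gutenberg \cite{KMP}. Our outer loop is a form of the proximity scaling of Hochbaum and Shanthikumar \cite{HS}, and our inner loop is the forward-reflected-backward method of Malitsky and Tam \cite{MT}.

Section~2 fixes the notation and introduces a model problem on an Eulerian graph. Section~3 constructs the preconditioner and presents the iteration, and Section~4 establishes its convergence and cost. Section~5 proves the main theorem and applies it to complementarity and stopping problems. Section~6 treats the nonlinear eigenproblem, and Section~7 concludes.

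\section{Preliminaries, notation and the model problem}

\subsection{Preliminaries and notation}

Inequalities, quotients and functions of vectors are componentwise. The symbol $\circ$ denotes the componentwise product, and $\one$ is the vector of ones. A $Z$-matrix has nonpositive off-diagonal entries. It is a nonsingular $M$-matrix if it has a nonnegative inverse. This holds if $Av>0$ for some $v>0$, or if $A+A^T$ is positive definite, and the property passes to principal submatrices \cite[Chapter~6]{BP}.

The comparison matrix $\langle A\rangle$ has diagonal entries $|a_{ii}|$ and off-diagonal entries $-|a_{ij}|$. We call $A$ an $H_+$-matrix if its diagonal is positive and $\langle A\rangle$ is a nonsingular $M$-matrix, and we then put
\[
\kappa(A)=\|A\|_\infty\|\langle A\rangle^{-1}\|_\infty .
\]
For an $M$-matrix this is the usual condition number.

Throughout, $N\ge16$ is a known bound and all graphs and matrices have size $N^{O(1)}$. The notation $\Ot$ hides a factor $\log^{O(1)}N$. ``With high probability'' means with probability at least $1-N^{-c}$, for any fixed $c$. As in \cite{CKK18}, we count operations on real numbers. An evaluation of one scalar function counts as one operation.

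Let $G$ be a directed graph whose edges $e=(i,j)$, $i\ne j$, have weights $f_e>0$. It is \emph{Eulerian} if the total weight entering each vertex equals the total weight leaving it. Its Laplacian is given by $(L_Gx)_i=\sum_{e=(i,j)}f_e(x_i-x_j)$. For an Eulerian graph, the symmetric part $S_G$ and the skew-symmetric part $C_G$ of $L_G$ satisfy
\begin{equation}\label{forms}
x^TS_Gy=\frac12\sum_{e=(i,j)}f_e(x_i-x_j)(y_i-y_j),\qquad
x^TC_Gy=\frac12\sum_{e=(i,j)}f_e(x_jy_i-x_iy_j).
\end{equation}
We write $\|x\|_G^2=x^TS_Gx$. For an undirected edge $t=\{i,j\}$, let $w_t$ be half the total weight of the edges between $i$ and $j$, in both directions. The resistance $R(P)$ of a path $P$ is $\sum_{t\in P}1/w_t$. For a spanning tree $T$, we denote by $T_e$ the path in $T$ between the ends of $e$.

We use the following known results.

\begin{lemma}\label{known}
\begin{enumerate}
\item[\rm(a)] {\rm\cite{AN}} For a connected graph with $m$ edges, a spanning tree $T$ with $\sum_ef_eR(T_e)=O(m\log^2N)$ can be found in $\Ot(m)$ operations.
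\item[\rm(b)] {\rm\cite{CKP17}; see also \cite{JSSTZ}.} Let $G$ be a connected Eulerian graph with $n$ vertices, $m$ edges and weights between $N^{-O(1)}$ and $N^{O(1)}$. In $\Ot(m)$ operations one can find, with high probability, an Eulerian graph $\widetilde G$ on the same vertices with $\Ot(n)$ edges such that, for all $x,y$,
\[
|x^T(L_G-L_{\widetilde G})y|\le\tfrac14\|x\|_G\|y\|_G .
\]
\item[\rm(c)] {\rm\cite[Theorem 2]{AJSS}, with the solver of \cite{CKK18}.} Let $M$ be a nonsingular $M$-matrix with $m$ nonzero entries and $\kappa(M)\le N^{O(1)}$. In $\Ot(m)$ operations one can find, with high probability, vectors $r,s$ with $|Mr-\one|\le\frac12\one$ and $|M^Ts-\one|\le\frac12\one$.
\end{enumerate}
\end{lemma}

\subsection{The model problem}

Let $I$ be a box with compact sides $I_i=[a_i,b_i]$, and let $\varphi_i:I_i\to\mathbb R$ be nondecreasing. Fill in its jumps by setting
\[
\widehat\varphi_i(t)=[\varphi_i(t-),\varphi_i(t+)]\cap\mathbb R,\qquad
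\text{with }\varphi_i(a_i-)=-\infty,\quad\varphi_i(b_i+)=+\infty .
\]
The precise meaning of (\ref{intro}) is
\begin{equation}\label{prob}
x\in I,\qquad -(Ax)_i\in\widehat\varphi_i(x_i)\quad\text{for all }i .
\end{equation}
For $\alpha>0$, the map $(\mathrm{id}+\widehat\varphi_i/\alpha)^{-1}:\mathbb R\to I_i$ is single valued, nondecreasing and $1$-Lipschitz. The solutions of (\ref{prob}) are the fixed points of $x\mapsto(\mathrm{id}+\widehat\varphi)^{-1}(x-Ax)$, so a solution exists by Brouwer's theorem. Two solutions $x,y$ satisfy $(x-y)^TA(x-y)\le0$. Hence the solution is unique if $A+A^T$ is positive definite. It then remains the solution if $I$ is replaced by a smaller box that contains it.

From now on, every graph has a \emph{ground vertex} $0$, and all vectors on it satisfy $x_0=0$. An Eulerian graph $G$ is \emph{$\chi$-bounded} if
\[
\chi^{-1}\|x\|_\infty\le\|x\|_G\le\chi\|x\|_\infty\quad\text{for all such }x .
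\]
In particular, it is connected. The \emph{model problem} on $G$ is (\ref{prob}) with $A$ equal to $L_G$ without its row and column $0$. This $A$ is a nonsingular $M$-matrix with $A\one\ge0$, and $A+A^T$ is positive definite.

The first basic property is that a coarse interpolant of $\varphi$ locates the solution, however irregular $\varphi$ may be.

\begin{lemma}\label{interp}
Let $\widetilde\varphi_i$ be the piecewise linear interpolant of $\varphi_i$ on a grid in $I_i$ that contains both end points and has mesh size at most $h$. Let $x$ and $\widetilde x$ solve the model problem for $\varphi$ and $\widetilde\varphi$, respectively. Then $\|x-\widetilde x\|_\infty\le h$.
\end{lemma}

\begin{proof}
Put $d=\widetilde x-x-h\one$, and suppose that $Z=\{i:d_i>0\}$ is not empty. For $i\in Z$ there is a grid point $t$ with $x_i<t<\widetilde x_i$. Therefore
\[
-(Ax)_i\le\varphi_i(t)=\widetilde\varphi_i(t)\le-(A\widetilde x)_i .
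\]
Since $A\one\ge0$, we get $(Ad)_i\le0$ on $Z$. As $d\le0$ outside $Z$ and $A$ is a $Z$-matrix, it follows that $A_{ZZ}d_Z\le0$. Hence $d_Z\le0$, a contradiction. Exchanging $x$ and $\widetilde x$ gives the other inequality.
\end{proof}

\section{The inner-outer iteration and some basic properties}

In this section $G$ is a $\chi$-bounded Eulerian graph with $m$ edges, $\beta\ge1$ is a parameter, and $\chi,\beta\le N^{O(1)}$.

\subsection{The preconditioner}

Let $F$ be a rooted spanning forest of the undirected graph underlying $G$. We call its roots the \emph{coarse vertices}. For each edge $e=(i,j)$ of $G$ we define two \emph{anchors} $i',j'$:
\begin{itemize}
\item if $i$ and $j$ lie in different trees, then $i'$ and $j'$ are their roots;
\item otherwise $i'=j'$ is their lowest common ancestor.
\end{itemize}
Let $P_e$ and $P'_e$ be the paths in $F$ from $i$ to $i'$ and from $j$ to $j'$. We write $|x|_P$ for the total variation of $x$ along a path or walk $P$, and
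\[
\|x\|_F^2=\sum_{t=\{i,j\}\in F}w_t(x_i-x_j)^2\le\|x\|_G^2 .
\]
The next lemma is a variant of the constructions in \cite{ST,Mad,CPW}.

\begin{lemma}\label{forest}
In $\Ot(m\beta)$ operations one can find $F$ and a number $\Lambda$, $1\le\Lambda=O(\beta\log^2N)$, with the following properties.
\begin{enumerate}
\item[\rm(i)] The vertex $0$ is coarse, and there are at most $2\lfloor m/\beta\rfloor$ other coarse vertices.
\item[\rm(ii)] The subtree of each noncoarse vertex has at most $\Lambda$ vertices.
\item[\rm(iii)] For all $x$,
\begin{equation}\label{load}
\sum_ef_e\big(|x|_{P_e}^2+|x|_{P'_e}^2\big)\le\Lambda\|x\|_F^2 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Take the tree $T$ of Lemma~\ref{known}(a), rooted at $0$. Give each vertex $i$ the mass $\sum_e(1+f_eR(T_e))$, summed over the edges incident to $i$. The total mass is $\Omega=O(m\log^2N)$. Put $\theta=\beta\Omega/m$ and $\Lambda=2\theta$.

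Process $T$ from the leaves upwards. Whenever the remaining subtree of a vertex has mass greater than $\theta$, select that vertex and remove its subtree. At most $\lfloor m/\beta\rfloor$ vertices are selected. Add $0$, and close the set under lowest common ancestors in $T$. The result is the set of coarse vertices, and (i) holds.

Each component $Q$ of $T$ without the coarse vertices has mass at most $\theta$. It is adjacent in $T$ to one or two coarse vertices. If there are two, call the path between them the \emph{spine} of $Q$. For an edge $t$ of the spine, let $c_t$ be the sum of $f_e$ over the pairs $(e,i)$ such that $i\in Q$ is an end of $e$ and $t\in T_e$. Then $\sum_tc_t/w_t\le\theta$. So the spine edge $t_Q$ that minimizes $c_t$ satisfies
\begin{equation}\label{spine}
c_{t_Q}R(\text{spine of }Q)\le\theta .
\end{equation}
Delete from $T$ all the edges $t_Q$ and all edges between two coarse vertices. Each tree of the remaining forest $F$ has exactly one coarse vertex, which we take as its root. Property (ii) holds because $|Q|\le\theta$. Computing all the $c_t$ directly costs $\Ot(m\theta)$.

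Let $i\in Q$ be an end of $e$, and let $P$ be the path from $i$ to its anchor. All edges of $P$ have an end in $Q$. We distinguish three cases.
\begin{itemize}
\item If the ends of $e$ lie in the same tree of $F$, then $P\subseteq T_e$.
\item If they lie in different trees and $T_e$ does not contain $t_Q$ (or $Q$ has no spine), then $T_e$ passes through the root of $i$. Again $P\subseteq T_e$.
\item If $t_Q\in T_e$, then $P$ lies in the union of $T_e$ and the spine.
\end{itemize}
By (\ref{spine}), the sum of $f_eR(P)$ over all pairs $(e,i)$ with $i\in Q$ is therefore at most $2\theta$. The Cauchy--Schwarz inequality bounds $|x|_P^2$ by $R(P)$ times the part of $\|x\|_F^2$ carried by the edges with an end in $Q$. These edge sets are disjoint for different $Q$, and $P$ is empty when $i$ is coarse. This proves (\ref{load}).
\end{proof}

Let $K$ be the graph obtained by contracting each tree of $F$ to its root. It has an edge $(i',j')$ of weight $f_e$ for every $e=(i,j)$ with $i'\ne j'$, and it is Eulerian. It is also $\chi$-bounded, because $\|x\|_K$ is the $G$-norm of the extension of $x$ that is constant on each tree. Matrices on the coarse vertices are padded with zeros when applied to vectors on $G$. The following estimate is the key to the nonsymmetric case.

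\begin{lemma}\label{area}
Let $\nu(x)^2=\Lambda\|x\|_F^2+\|x\|_K^2$. Then, for all $x,y$,
\[
\|x\|_G^2\le3\nu(x)^2,\qquad
\|x\|_K^2\le\tfrac92\Lambda\|x\|_G^2,\qquad
|x^T(C_G-C_K)y|\le12\,\nu(x)\nu(y).
\]
\end{lemma}

\begin{proof}
For $e=(i,j)$, put $q_e(x)=|x|_{P_e}+|x|_{P'_e}+|x_{i'}-x_{j'}|$. By (\ref{load}),
\begin{equation}\label{q}
\sum_ef_eq_e(x)^2\le3\big(\Lambda\|x\|_F^2+2\|x\|_K^2\big)\le6\nu(x)^2 .
\end{equation}
The first inequality of the lemma follows from $|x_i-x_j|\le q_e(x)$. In the same way, the bound $|x_{i'}-x_{j'}|\le|x|_{P_e}+|x|_{P_e'}+|x_i-x_j|$ gives
\[
\|x\|_K^2\le\tfrac32\big(\Lambda\|x\|_F^2+2\|x\|_G^2\big)\le\tfrac92\Lambda\|x\|_G^2 .
\]

For the third inequality, fix $x,y$. For a walk $W$, let $\mathcal A(W)$ be the sum of $\frac12(x_vy_u-x_uy_v)$ over its steps $u\to v$. Reversing a step changes the sign of its term. If $W$ is closed, then $\mathcal A(W)$ is the signed area enclosed by the plane polygon with vertices $(y_u,x_u)$, and it does not change when constants are added to $x$ and $y$. We may then assume that $|x_u|\le\frac12|x|_W$ and $|y_u|\le\frac12|y|_W$ on $W$. From
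\[
x_vy_u-x_uy_v=y_u(x_v-x_u)-x_u(y_v-y_u)
\]
we obtain
\begin{equation}\label{iso}
|\mathcal A(W)|\le\tfrac12|x|_W|y|_W\quad\text{for every closed walk }W .
\end{equation}

Let $W_e$ be the closed walk that descends from $i'$ to $i$ along $P_e$, crosses $e$, ascends from $j$ to $j'$ along $P'_e$, and returns to $i'$ in one step. By (\ref{forms}),
\[
\sum_ef_e\mathcal A(W_e)=x^T(C_G-C_K)y+\sum_ef_e\big(\mathcal A(P'_e)-\mathcal A(P_e)\big).
\]
We claim that the last sum vanishes. Let $t$ be an edge of $F$, and let $Y$ be the set of vertices below it. Then $t\in P_e$ exactly when $e$ leaves $Y$, and $t\in P'_e$ exactly when $e$ enters $Y$. So the term of $t$ has as its coefficient the weight entering $Y$ minus the weight leaving $Y$. This is zero because $G$ is Eulerian.

Finally, $|x|_{W_e}\le2q_e(x)$. Hence (\ref{iso}), the Cauchy--Schwarz inequality and (\ref{q}) yield
\[
|x^T(C_G-C_K)y|\le2\sum_ef_eq_e(x)q_e(y)\le12\,\nu(x)\nu(y).\qedhere
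\]
\end{proof}

The graph $K$ has few vertices but may have many edges, so we sparsify it. We first bound its weights from below. Put $\omega=1/(20m\chi^2)$. Replace each edge $(i,j)$ with $i,j\ne0$ and weight less than $\omega$ by edges $(i,0)$ and $(0,j)$ of the same weight. Then add $\omega$ to the weights of $(i,0)$ and $(0,i)$ for every coarse $i\ne0$, and merge parallel edges. The graph stays Eulerian, and its weights lie between $\omega$ and $N^{O(1)}$. The form $x^TL_Ky$ changes by at most
\[
2m\omega\|x\|_\infty\|y\|_\infty\le\tfrac1{10}\|x\|_K\|y\|_K .
\]
Lemma~\ref{known}(b) now gives an Eulerian graph $\widetilde K$ on the coarse vertices, with $\Ot(m/\beta)$ edges, such that
\begin{equation}\label{sparse}
|x^T(L_K-L_{\widetilde K})y|\le\tfrac12\|x\|_K\|y\|_K .
\end{equation}
If $0$ is the only coarse vertex, then $\widetilde K$ has no edges.

The \emph{preconditioner} $H$ consists of $\widetilde K$ together with each edge $t\in F$, taken in both directions with weight $\Lambda w_t$. Thus
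\[
\|x\|_H^2=\Lambda\|x\|_F^2+\|x\|_{\widetilde K}^2,\qquad C_H=C_{\widetilde K}.
\]
The \emph{coarse graph} $G'$ is the Eulerian graph with Laplacian $128S_{\widetilde K}+C_{\widetilde K}$. It is obtained by taking every edge of $\widetilde K$ with $129/2$ times its weight, and its reverse with $127/2$ times that weight.

\begin{lemma}\label{precond}
Let $E=L_G-C_H$. Then $x^TEx=\|x\|_G^2$, and
\[
\frac1{8\Lambda}\|x\|_H^2\le\|x\|_G^2\le6\|x\|_H^2,\qquad |x^TEy|\le32\|x\|_H\|y\|_H .
\]
The graph $G'$ is $14\chi$-bounded and has $\Ot(m/\beta)$ edges.
\end{lemma}

\begin{proof}
By (\ref{sparse}), $\frac12\|x\|_K^2\le\|x\|_{\widetilde K}^2\le\frac32\|x\|_K^2$. This proves the bound for $G'$, and it shows that $\nu(x)^2\le2\|x\|_H^2$. Lemma~\ref{area} then gives $\|x\|_G^2\le6\|x\|_H^2$ and $\|x\|_H^2\le(1+\frac{27}4)\Lambda\|x\|_G^2$.

The bound (\ref{sparse}) also holds for the transpose, and hence for the skew-symmetric part $C_K-C_{\widetilde K}$. Writing $E=S_G+(C_G-C_K)+(C_K-C_{\widetilde K})$, we get
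\[
|x^TEy|\le(3+12+\tfrac12)\,\nu(x)\nu(y)\le31\|x\|_H\|y\|_H.\qedhere
\]
\end{proof}

\subsection{The inner-outer iteration}

Let $\widetilde\varphi_i$ interpolate $\varphi_i$ at nine equally spaced points of $I_i$, including the end points. To solve the model problem for $\widetilde\varphi$, we treat $E$ explicitly and $C_H+\widetilde\varphi$ implicitly. Given $x^{(k)}$ and $x^{(k-1)}$, the next iterate approximates the solution $z\in I$ of
\begin{equation}\label{step}
\big(c-(128S_H+C_H)z\big)_i\in\widehat{\widetilde\varphi}_i(z_i)\quad(i\ne0),\qquad
c=128S_Hx^{(k)}-E\big(2x^{(k)}-x^{(k-1)}\big).
\end{equation}
The noncoarse unknowns can be eliminated from (\ref{step}) exactly. For a noncoarse vertex $i$, let $\pi(i)$ be its parent in $F$ and put $\alpha_i=128\Lambda w_{\{i,\pi(i)\}}$. From the leaves upwards, define
\begin{equation}\label{elim}
\psi_i(t)=\widetilde\varphi_i(t)-c_i+\sum_{j:\pi(j)=i}\alpha_j\big(t-J_j(t)\big)\quad(t\in I_i),\qquad
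J_i=(\mathrm{id}+\widehat\psi_i/\alpha_i)^{-1}.
\end{equation}
Here $\psi_i$ is defined for all $i\ne0$, and $J_i$ for noncoarse $i$.

\begin{lemma}\label{elimlem}
The coarse part of $z$ solves the model problem on $G'$ for the functions $\psi_i$, and $z_i=J_i(z_{\pi(i)})$ at each noncoarse vertex. These relations extend an approximate coarse solution to a point of $I$ with the same error in the maximum norm. The functions (\ref{elim}) can be tabulated in $\Ot(m\beta)$ operations, after which an evaluation costs $O(\log N)$.
\end{lemma}

\begin{proof}
Each $J_j$ is nondecreasing and $1$-Lipschitz, so $t-J_j(t)$ is continuous and nondecreasing. By induction, each $\psi_i$ is continuous, nondecreasing and piecewise linear.

Suppose that $z_j=J_j(z_i)$ for the children $j$ of $i$. If $i$ is noncoarse, row $i$ of (\ref{step}) reads $\alpha_i(z_{\pi(i)}-z_i)\in\widehat\psi_i(z_i)$, which means that $z_i=J_i(z_{\pi(i)})$. If $i$ is coarse, it reads $-(L_{G'}z)_i\in\widehat\psi_i(z_i)$. Errors do not grow in the extension, because $J_i$ is $1$-Lipschitz.

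If the subtree of $i$ has $n_i$ vertices, then $\psi_i$ and $J_i$ have at most $9n_i$ breakpoints. They are obtained from those of the children by sorting and adding slopes, in $\Ot(n_i)$ operations. By Lemma~\ref{forest}(ii), $\sum_in_i=O(m\Lambda)$. Evaluation is done by binary search.
\end{proof}

We apply the construction repeatedly to get graphs $G_0=G$ and $G_{\ell+1}=G_\ell'$, until only the ground vertex is left. This hierarchy does not depend on $\varphi$ or $I$ and is built once. The resulting method is Algorithm~\ref{alg}. Its parameters $k_{\max}$ and $\zeta$ are fixed in Theorem~\ref{conv}.

\begin{algorithm}[ht]
\begin{enumerate}
\item If $0$ is the only vertex of $G$, return $0$.
\item {\bf while} the largest side length $\Delta$ of $I$ exceeds {\sf tol}
\item \quad Form the nine-point interpolants $\widetilde\varphi_i$ on $I_i$, and choose $x^{(0)}=x^{(-1)}\in I$.
\item \quad {\bf for} $k=0,1,\dots,k_{\max}-1$
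\item \qquad Compute $c$ from (\ref{step}) and tabulate the functions (\ref{elim}).
\item \qquad Call {\sc Solve} on $G'$, with $\psi$, the coarse sides of $I$ and tolerance $\zeta\Delta$.
\item \qquad Extend the result by the maps $J_i$ to obtain $x^{(k+1)}$.
\item \quad Replace each $I_i$ by $I_i\cap\big[x_i^{(k_{\max})}-\Delta/4,\ x_i^{(k_{\max})}+\Delta/4\big]$.
\item Return a point of $I$.
\end{enumerate}
\caption{{\sc Solve}$(G,\varphi,I,{\sf tol})$}
\label{alg}
\end{algorithm}

\section{Convergence analysis and complexity}

\subsection{Linear convergence of the inner iteration}

The proof below adapts the Lyapunov function of \cite{MT} to the norm of $H$ and to inexact steps.

\begin{theorem}\label{conv}
There are $k_{\max}=O(\Lambda\log N)$ and $\zeta=N^{-O(1)}$, independent of $\varphi$ and $I$, with the following property. If the calls in step 6 meet their tolerance, then each pass through steps 3--8 keeps the solution in $I$ and reduces $\Delta$ by at least one half.
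\end{theorem}

\begin{proof}
Write $\|\cdot\|$ for $\|\cdot\|_H$, and let $\widetilde x$ solve the model problem for $\widetilde\varphi$. Define
\[
V(e,d)=64\|e\|^2-e^TEd+16\|d\|^2 .
\]
Lemma~\ref{precond} gives $|e^TEd|\le32\|e\|^2+8\|d\|^2$, so
\begin{equation}\label{V}
32\|e\|^2+8\|d\|^2\le V(e,d)\le96\|e\|^2+24\|d\|^2 .
\end{equation}
In particular, $V$ is a positive definite quadratic form and $\sqrt V$ is a norm on pairs of vectors.

Let $z$ solve (\ref{step}) exactly, and put
\[
e=x^{(k)}-\widetilde x,\qquad d=x^{(k)}-x^{(k-1)},\qquad e_+=z-\widetilde x,\qquad d_+=z-x^{(k)} .
\]
We have $-((E+C_H)\widetilde x)_i\in\widehat{\widetilde\varphi}_i(\widetilde x_i)$. Subtract this from (\ref{step}) and take the inner product with $e_+$. The monotonicity of $\widetilde\varphi$ and the identity $e_+^TC_He_+=0$ give
\[
128\,e_+^TS_Hd_++e_+^TE(e+d)\le0 .
\]
Since $e=e_+-d_+$, the terms on the left satisfy
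\begin{align*}
128\,e_+^TS_Hd_+&=64\big(\|e_+\|^2-\|e\|^2+\|d_+\|^2\big),\\
e_+^TEe&=\|e_+\|_G^2-e_+^TEd_+,\\
e_+^TEd&=e^TEd+d_+^TEd\ \ge\ e^TEd-16\|d_+\|^2-16\|d\|^2 .
\end{align*}
Adding them, we obtain
\[
V(e_+,d_+)+\|e_+\|_G^2+32\|d_+\|^2\le V(e,d).
\]
By Lemma~\ref{precond} and (\ref{V}), the second and third terms together are at least $V(e_+,d_+)/(768\Lambda)$.

The computed iterate is $x^{(k+1)}=z+\xi$, where $\|\xi\|_\infty\le\zeta\Delta$ by Lemma~\ref{elimlem}. Let $V_k=V(x^{(k)}-\widetilde x,\,x^{(k)}-x^{(k-1)})$. As $V(\xi,\xi)\le120\|\xi\|^2$, the triangle inequality yields
\[
\sqrt{V_{k+1}}\le\Big(1+\frac1{768\Lambda}\Big)^{-1/2}\sqrt{V_k}+11\|\xi\| .
\]
The norms $\|\cdot\|$ and $\|\cdot\|_\infty$ agree up to a factor $N^{O(1)}$, and $\|x^{(0)}-\widetilde x\|_\infty\le\Delta$. Therefore
\[
\|x^{(k)}-\widetilde x\|_\infty\le N^{O(1)}\Delta\left[\Big(1+\frac1{768\Lambda}\Big)^{-k/2}+\Lambda\zeta\right].
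\]
For suitable $k_{\max}$ and $\zeta$ of the stated sizes, this is at most $\Delta/8$ at $k=k_{\max}$. By Lemma~\ref{interp}, $\widetilde x$ is within $\Delta/8$ of the solution for $\varphi$. So the box formed in step 8 contains that solution, and its sides have length at most $\Delta/2$.
\end{proof}

\subsection{Almost linear complexity}

\begin{theorem}\label{model}
Let $G$ be an $N^{O(1)}$-bounded Eulerian graph with $m$ edges, and let the sides of $I$ have length at most $\Delta$. For ${\sf tol}\ge N^{-O(1)}\Delta$, Algorithm~\ref{alg} solves the model problem with error at most {\sf tol} in the maximum norm, with high probability. It uses $\mathcal T(m,N)$ operations, including the construction of the hierarchy, and evaluates each $\varphi_i$ only $O(\log N)$ times.
\end{theorem}

\begin{proof}
Let $m_\ell$ be the number of edges of $G_\ell$, and suppose that $G$ is $\chi$-bounded. By Lemma~\ref{precond}, $G_\ell$ is $14^\ell\chi$-bounded. Our choice of $\beta$ will at least halve the number of edges at each level. Thus $\ell\le1+\log_2m$, and all levels are $N^{O(1)}$-bounded with a common exponent. With high probability all the sparsifiers satisfy (\ref{sparse}). Correctness then follows from Theorem~\ref{conv}, by induction from the coarsest level.

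Let $\tau_\ell$ be the cost of one pass through steps 3--8 at level $\ell$, where an evaluation may cost $O(\log N)$. A pass has $\Ot(\beta)$ inner steps. Each of them costs $\Ot(m_\ell\beta)$, plus $O(\log N)$ passes at level $\ell+1$. Hence there is $p=\log^{O(1)}N$, $p\ge2$, such that
\[
m_{\ell+1}\le\frac p\beta\,m_\ell,\qquad \tau_\ell\le p\big(\beta^2m_\ell+\beta\tau_{\ell+1}\big).
\]
Choose $\beta=2p\exp\big(\sqrt{\log m\,\log\log N}\big)$. By Lemma~\ref{forest}(i), the recursion ends as soon as $m_\ell<\beta$. Its depth $D$ is therefore at most $1+\sqrt{\log m/\log\log N}$. The powers of $\beta$ in the two recurrences cancel:
\[
\tau_0\le\sum_{\ell\le D}p^{\ell+1}\beta^{\ell+2}m_\ell\le m\beta^2\sum_{\ell\le D}p^{2\ell+1}\le m\beta^2p^{2D+2}.
\]
This has the form (\ref{cost}). There are $O(\log N)$ passes at level $0$, each of which evaluates every $\varphi_i$ nine times. Building the hierarchy costs $\Ot(m\beta)$.
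\end{proof}

\section{Solving problems with a general $M$-matrix or $H$-matrix}

We now reduce (\ref{prob}) to the model problem. Signs are removed by Gremban's doubling \cite{Gre}, and the matrix is scaled as in \cite{AJSS}. The scaling vectors come from one inexact step of inverse iteration on each side. They are positive for the same reason as the iterates in \cite{JLL}: the residual is componentwise smaller than the right-hand side.

\begin{theorem}\label{main}
Let $A$ be an $H_+$-matrix with $m$ nonzero entries, for example a nonsingular $M$-matrix. Let $I$ be a box whose sides have length at most $\Delta$, and let each $\varphi_i:I_i\to\mathbb R$ be nondecreasing. Let $0<\varepsilon<1$ and $N\ge\max\{16,m,\kappa(A),1/\varepsilon\}$. Then (\ref{prob}) has a unique solution $x^*$. With high probability, a point $x\in I$ with
\[
\|x-x^*\|_\infty\le\varepsilon\Delta
\]
can be computed in $\mathcal T(m,N)$ operations, using $O(\log N)$ evaluations of each $\varphi_i$.
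\end{theorem}

\begin{proof}
First let $A$ be an $M$-matrix. Dividing $A$ and $\varphi$ by a constant, we may assume that $\|A\|_\infty=1$. Take $r,s$ from Lemma~\ref{known}(c). Since $A^{-1}\ge0$ and $a_{ii}\le1$, we have $A^{-1}\one\ge\one$ and $A^{-T}\one\ge\one$. So all entries of $r$ and $s$ lie between $1/2$ and $N^{O(1)}$. The $Z$-matrix
\[
M=\diag(s)\,A\,\diag(r)
\]
has all row sums and all column sums at least $1/4$.

Form a graph $G$ with the following edges:
\begin{itemize}
\item an edge $(i,j)$ of weight $-M_{ij}$ for each nonzero off-diagonal entry;
\item an edge $(i,0)$ of weight $(M\one)_i$ for each $i$;
\item an edge $(0,j)$ of weight $(M^T\one)_j$ for each $j$.
\end{itemize}
This graph is Eulerian, it has $O(m)$ edges, and the matrix of its model problem is $M$. It is $N^{O(1)}$-bounded, since $\|y\|_G^2\ge\frac14\|y\|_2^2$ and its weights are at most $N^{O(1)}$. The substitution $x=r\circ y$ turns (\ref{prob}) into the model problem on $G$ for the functions $t\mapsto s_i\varphi_i(r_it)$ on $I_i/r_i$. This proves uniqueness. Theorem~\ref{model} with ${\sf tol}=\varepsilon\Delta/\|r\|_\infty$ gives the rest.

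For a general $H_+$-matrix, let $B$ contain the positive off-diagonal entries of $A$, and put
\[
A_2=\begin{pmatrix}A-B&-B\\-B&A-B\end{pmatrix}.
\]
This is a $Z$-matrix, and it maps $(v,v)$ to $(\langle A\rangle v,\langle A\rangle v)$. Taking $v=\langle A\rangle^{-1}\one$ shows that $A_2$ is a nonsingular $M$-matrix with $\kappa(A_2)=\kappa(A)$. Give the second block of unknowns the box $-I$ and the functions $t\mapsto-\varphi_i(-t)$. Since $A_2$ maps $(x,-x)$ to $(Ax,-Ax)$, each solution $x$ of (\ref{prob}) gives a solution $(x,-x)$ of the doubled problem. A solution of (\ref{prob}) exists, and the doubled problem has only one. So the first part of the proof applies.
\end{proof}

\begin{corollary}\label{apps}
With high probability, each of the following problems can be solved in $\mathcal T(m,N)$ operations, where $m$ is the size of the input and $N\ge\max\{16,m,1/\varepsilon\}$.
\begin{enumerate}
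\item[\rm(i)] The LCP
\[
x\ge0,\qquad Ax+q\ge0,\qquad x^T(Ax+q)=0
\]
for an $H_+$-matrix $A$ with $\kappa(A)\le N$, with error $\varepsilon\|\langle A\rangle^{-1}\|_\infty\|q\|_\infty$ in the maximum norm.
\item[\rm(ii)] The equation of a two-player stopping game,
\[
x=\min\big\{b,\ \max\{a,\ r+\gamma Px\}\big\},
\]
where $P$ is any stochastic matrix, $a\le b$ and $0\le\gamma\le1-1/N$, with error $\varepsilon\|b-a\|_\infty$.
\item[\rm(iii)] The optimal stopping equation $x=\max\{a,r+\gamma Px\}$ for such $P$ and $\gamma$, with error $\varepsilon\max\{\|a\|_\infty,\|r\|_\infty\}$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) The LCP has a solution $x$ \cite{CPS}. If $x_i>0$, then $(\langle A\rangle x)_i\le(Ax)_i=-q_i$. If $x_i=0$, then $(\langle A\rangle x)_i\le0$. Hence $x\le\langle A\rangle^{-1}|q|$. So $x$ solves (\ref{prob}) with $\varphi=q$ on the box with sides $[0,N\|q\|_\infty/\|A\|_\infty]$. Apply Theorem~\ref{main} with accuracy $\varepsilon/N$, noting that $1/\|A\|_\infty\le\|\langle A\rangle^{-1}\|_\infty$.

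(ii) This is (\ref{prob}) with $A=\mathrm{Id}-\gamma P$, $\varphi=-r$ and $I_i=[a_i,b_i]$. Here $\kappa(A)\le2N$.

(iii) The solution is at most $N\max\{\|a\|_\infty,\|r\|_\infty\}$. Apply (ii) with every $b_i$ equal to this number and with accuracy $\varepsilon/(2N)$.
\end{proof}

The clearing equation $x=\min\{b,\Pi^Tx+c\}$ of \cite{EN}, with $\Pi\ge0$ and $b,c\ge0$, is also of the form (\ref{prob}). Theorem~\ref{main} applies to it when the row sums of $\Pi$ are at most $1-1/N$.

\section{Computing the positive eigenvector of a nonlinear eigenproblem}

We turn to the problem
\begin{equation}\label{eig}
Ax+g(x)\circ x=\lambda x,\qquad x>0,
\end{equation}
with $\lambda$ prescribed and each $g_i$ increasing. For symmetric $A$, Newton's method for it is analyzed in \cite{CKMS}, and a Noda type iteration for a normalized version is given in \cite{Liu}. Theorem~\ref{main} does not apply directly, because $t\mapsto(g_i(t)-\lambda)t$ need not be monotone.

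We borrow the Noda shift. Instead of subtracting from $A$ the smallest of the quotients $(Ax)_i/x_i$, we subtract each quotient in its own row. A small regularization then makes the remaining nonlinearity monotone. The unknowns are scaled so that $1$ is a lower bound for the solution.

\begin{theorem}\label{eigthm}
Let $A$ be a $Z$-matrix of order $n$ with at most $m$ nonzero entries, where $m\ge n$. Suppose that $N\ge16$ bounds $m$, $\|A\|_\infty$, $|\lambda|$ and all $|g_i(1)|$, and that
\[
(t-s)/N\le g_i(t)-g_i(s)\le N(t-s)\qquad(1\le s\le t).
\]
If (\ref{eig}) has a solution $x^*\in[1,N]^n$, then with high probability a positive vector $x$ with $\|x/x^*-\one\|_\infty\le1/N$ can be computed in $\mathcal T(m,N)$ operations.
\end{theorem}

\begin{proof}
For $x\ge\one$ and $\eta\ge0$, put
\[
\rho_\eta(x)=\frac{Ax}x-\lambda\one+g(x)+\eta\log x .
\]
Let $x,y\ge\one$, and let $i$ maximize $x_i/y_i$. Since $A$ is a $Z$-matrix, $(Ax)_i/x_i\ge(Ay)_i/y_i$. Hence
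\begin{equation}\label{cmp}
\rho_\eta(x)_i-\rho_\eta(y)_i\ge(\eta+1/N)\log(x_i/y_i)\qquad\text{if }x_i\ge y_i .
\end{equation}

By Brouwer's theorem, there is a point $x^\eta$ of the box $[\one,x^*]$ that equals the projection of $x^\eta-\rho_\eta(x^\eta)$ onto this box. If $x^\eta_i=x^*_i$, then (\ref{cmp}) gives $\rho_\eta(x^\eta)_i\ge\rho_\eta(x^*)_i\ge0$. It follows that
\[
\rho_\eta(x^\eta)\ge0,\qquad \rho_\eta(x^\eta)_i=0\quad\text{whenever }x_i^\eta>1 .
\]
These properties and (\ref{cmp}) imply
\begin{equation}\label{path}
x^\eta\le x^{\eta'}\quad(\eta'\le\eta),\qquad \|\log(x^*/x^\eta)\|_\infty\le N\eta\log N .
\end{equation}

The iteration maintains a pair $(x,\eta)$ such that
\begin{equation}\label{inv}
\one\le x\le x^\eta,\qquad \rho_\eta(x)\ge-\tfrac\eta2\one .
\end{equation}
This holds at the start for $x=\one$ and $\eta=1+2\|\rho_0(\one)\|_\infty=O(N)$. Given (\ref{inv}), the inequality (\ref{cmp}) shows that $x^\eta\le e^{1/2}x\le2x$. Define
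\[
M=\diag(x)^{-1}A\diag(x)-\diag\Big(\frac{Ax}x-\frac\eta2\one\Big)
\]
and, for $1\le t\le2$,
\[
\varphi_i(t)=t\big(g_i(x_it)-g_i(x_i)\big)+t\Big(\rho_\eta(x)_i-\frac\eta2+\eta\log t\Big).
\]
The matrix $M$ is a $Z$-matrix with $M\one=\frac\eta2\one$. So it is a nonsingular $M$-matrix, and $\kappa(M)\le N^{O(1)}$ as long as $\eta\ge N^{-5}$. The first term of $\varphi_i$ is nondecreasing. The second has derivative $\rho_\eta(x)_i+\eta/2+\eta\log t$, which is nonnegative by (\ref{inv}). A direct calculation gives
\[
Mw+\varphi(w)=w\circ\rho_\eta(x\circ w).
\]
Therefore $x^\eta/x$ is the solution of (\ref{prob}) for $M$, $\varphi$ and the box $[1,2]^n$.

By Theorem~\ref{main}, we can compute a vector $w$ within $\delta$ of this solution, where $\delta$ is any fixed negative power of $N$. Put $x^+=\max\{\one,\,x\circ(w-\delta\one)\}$. Then $x^+\le x^\eta$ and $\|x^+-x^\eta\|_\infty\le2N\delta$. The map $\rho_\eta$ is $N^{O(1)}$-Lipschitz on $[1,N]^n$, so we can choose $\delta\le N^{-4}$ such that $\rho_\eta(x^+)\ge-\frac\eta8\one$. Now put
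\[
\eta^+=\eta\Big(1-\frac1{8\log N}\Big).
\]
Then $\rho_{\eta^+}(x^+)\ge-\frac\eta4\one\ge-\frac{\eta^+}2\one$, and $x^+\le x^{\eta^+}$ by (\ref{path}). Thus $(x^+,\eta^+)$ satisfies (\ref{inv}).

After $O(\log^2N)$ steps, a step is carried out with $\eta\le N^{-4}$. By (\ref{path}), its output $x^+$ has the required accuracy.
\end{proof}

Every outer iterate of this method is positive, and the final error is small relative to each component.

\section{Conclusions}

We have shown that an arbitrary nondecreasing componentwise nonlinearity, together with bound constraints, can be added to a sparse nonsymmetric $M$-matrix or $H_+$-matrix at only a subpolynomial increase in cost. The proof rests on three facts. The comparison principle allows any nonlinearity to be replaced by a nine-point interpolant. Elimination along a forest preserves the form of the problem. Finally, the area estimate of Lemma~\ref{area} makes the number of coarse solves proportional, up to logarithms, to the reduction in size. Almost linear time algorithms follow for complementarity problems, stopping problems and games, and the nonlinear positive eigenvector.

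The results concern asymptotic operation counts in real arithmetic. We have not carried out a rounding error analysis or numerical experiments, and the constants were chosen for ease of proof. It remains open whether the subpolynomial factor in (\ref{cost}) can be reduced to a polylogarithmic one.

\end{document}
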